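\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Ee}{\mathcal E}
\newcommand{\size}[1]{\lVert #1\rVert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{The isoperimetric spectrum of subgroups of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $x^\alpha$ is the Dehn function of any finitely presented group, then it is the Dehn function of a finitely presented subgroup of a CAT(0) group, and we characterize the exponents that occur. When $\alpha\geq 2$ is computable in linear space (for instance, algebraic), the CAT(0) group can be taken to be cubical, of dimension $3$, and contained in a right-angled Artin group.
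\end{abstract}

\maketitle

\section{Introduction}

A CAT(0) group satisfies a quadratic isoperimetric inequality, but its finitely presented subgroups need not. Their Dehn functions can be exponential, or polynomial of any degree \cite{BBMS,BRS}, and this happens already in right-angled Artin groups \cite{Br,BS}. Iterated exponentials also occur in CAT(0) groups \cite{BT}. Non-integer exponents were found by Brady and Forester \cite{BF}, who realized $x^\alpha$ inside a $6$--dimensional CAT(0) group whenever $\alpha=2n\log_m(1+\sqrt2)\geq2$ for integers $m,n$.

These exponents are dense in $[2,\infty)$, but they are a small part of the \emph{isoperimetric spectrum}, the set of $\alpha\geq1$ such that $x^\alpha$ is the Dehn function of a finitely presented group. The spectrum misses the interval $(1,2)$ and has no other gap \cite{BB}. It contains every $\alpha\geq2$ whose first $i$ digits can be computed in time $O(2^{2^i})$, by theorems of Sapir, Birget and Rips \cite{SBR} for $\alpha\geq4$ and of Olshanskii \cite{Ol} in general. Sapir \cite{Sa} deduced a description of the spectrum conditional on $\mathrm{P}=\mathrm{NP}$.

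We prove that subgroups of CAT(0) groups realize the whole spectrum. The proof also describes the spectrum unconditionally. Call a real number $\alpha$ \emph{minimax} if there is an integer-valued function $V$ of two binary strings, computable in polynomial time, such that
\[
\max_{|w|=m}\ \min_{|w'|=m}V(w,w')\ =\ \alpha\log_2m+O(1).
\]

\begin{thma}
For a real number $\alpha\geq2$ the following are equivalent:
\begin{enumerate}
\item $x^\alpha$ is the Dehn function of a finitely presented subgroup of a \textup{CAT(0)} group;
\item $x^\alpha$ is the Dehn function of a finitely presented group;
\item $\alpha$ is minimax.
\end{enumerate}
\end{thma}

The dimension of the ambient group in Theorem A depends on $\alpha$. For a smaller class of exponents we obtain the least possible dimension. Say that $\alpha$ is \emph{computable in linear space} if a Turing machine can approximate it to within $2^{-i}$ in space $O(i)$.

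\begin{thmb}
Let $\alpha\geq2$ be computable in linear space. There is a compact non-positively curved cube complex of dimension $3$ whose fundamental group embeds in a right-angled Artin group and contains a finitely presented subgroup with Dehn function $x^\alpha$.
\end{thmb}

This covers all algebraic $\alpha\geq2$, the numbers $e$ and $\pi$, and all the exponents of \cite{BF}. Dimension $2$ is impossible for $\alpha>2$: in the fundamental group of a compact non-positively curved $2$--complex, every finitely presented subgroup is CAT(0) \cite[II.5.27]{BH}. To our knowledge, Theorem B gives the first non-integer exponents in right-angled Artin groups. We do not know whether it holds for every minimax $\alpha\geq 2$.

\subsection*{Comparison with prior constructions}
The exponents in \cite{BB,BF} come from self-similar diagrams. Ours come from machines, as in \cite{SBR,Ol}. We use a simple form of Sapir's $S$--machines. The practice of controlling such a machine by repeatedly moving the contents of a tape is taken from \cite{OS,Ol}, and the reduction to $\alpha<3$ also appears in \cite{Ol}. Our groups have no hub relation, and their tapes are arranged in a line instead of a circle. Both features are used in the embedding. The one deep result we quote is the embedding theorem of Birget, Olshanskii, Rips and Sapir \cite{BORS}.

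\subsection*{The embedding method}
With its tapes in a line, the group of a machine is an iterated amalgam over retracts. We show that such an amalgam embeds in a CAT(0) group whenever its factors do (Lemma \ref{cat0}). As in \cite{BF}, the gluing in the ambient space takes place along diagonals of products. For Theorem B we write down the ambient cube complex directly.

\subsection*{An overview of the construction}
Suppose a computation of length $n$ begins and ends with short words, and holds a word $n^\beta$ times longer for much of the time between. Placing copies of it side by side gives a diagram with perimeter about $n$ and area about $n^{2+\beta}$. For Theorem B, a machine with two counters attains a prescribed ratio of this kind and never exceeds it.

Theorem A needs a maximum and a minimum. The maximum over $w$ is supplied by the maximum in the definition of the Dehn function. For the minimum we use two machines. The first defines a group $O$ with elements $z_w$ whose translation lengths are minima over $w'$. The second writes powers of $z_w$ on a tape with values in $O$.

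\subsection*{Computing the Dehn function}
Proposition \ref{upper} reduces the upper bound to diagrams crossing a bounded number of tapes. It replaces the combinatorial measures of \cite{OS,Ol} by a heavy path decomposition, in the sense of \cite{ST}. Machines are built in Section \ref{sec:machines}, groups in Section \ref{sec:groups}, and embeddings in Section \ref{sec:embed}. Areas are estimated in Sections \ref{sec:ladders}--\ref{sec:A}.

\section{Preliminaries}

\subsection*{Dehn functions}
Write $f\preceq g$ if $f(x)\leq Cg(Cx)+Cx$ for some $C$. Dehn functions $\delta$ are taken up to the resulting equivalence $\simeq$, and may be computed in the universal cover of any finite complex with the given fundamental group. We write $f\lesssim g$ if $f\leq Cg$ with $C$ depending only on the machines and groups under discussion, and $f\asymp g$ if also $g\lesssim f$.

For $\alpha\geq2$, the bound $\delta\preceq x^\alpha$ passes to free and direct products. To prove $\delta\succeq x^\alpha$ it suffices to find loops of length $\lesssim n_i$ and area $\gtrsim n_i^\alpha$, where $n_i\to\infty$ and $n_{i+1}/n_i$ is bounded. A null-homotopic word of length $n$ and area $N$ is freely equal to a product of $N$ conjugates of relators, with conjugators of length $\lesssim N+n$.

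\subsection*{Exponents}
The numbers computable in linear space form a field. By bisection and the usual power series, it contains the real algebraic numbers and the logarithms of its positive elements. The set of minimax numbers is invariant under adding integers.

The next lemma is in the spirit of the necessary conditions in \cite{SBR,Sa}.

\begin{lemma}\label{necessary}
If $\alpha>1$ lies in the isoperimetric spectrum, then $\alpha$ is minimax.
\end{lemma}

\begin{proof}
Take a finite presentation with $\delta(n)\asymp n^\alpha$ for large $n$. There is an integer $c$ such that, for large $n$, every null-homotopic word of length at most $n$ has a least-area expression as a product of conjugates of relators that can be encoded in $n^c$ bits. We allow encodings to be padded.

Let $|w|=|w'|=m$ and $n=\lfloor m^{1/c}\rfloor$. Suppose $w$ encodes a product whose free reduction has length at most $n$. Let $N(w,w')$ be the number of factors in $w'$ if $w'$ encodes a freely equal product, and the number of factors in $w$ otherwise. For all other $w$ let $N(w,w')=0$. Then $\max_w\min_{w'}N=\delta(n)$ for large $m$, and we take $V=c\lfloor\log_2(N+1)\rfloor$.
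\end{proof}

\subsection*{Machines}
A \emph{machine} consists of a finite connected oriented graph $\Theta$ and finitely many \emph{registers}, each holding an element of its own finitely generated free group. An edge $e$ \emph{writes} an element $\lambda_i(e)$ on register $i$. It also \emph{locks} some set of registers, on which it writes $1$. The reversed edge writes the inverse elements and locks the same registers.

A \emph{configuration} $W$ is a vertex of $\Theta$ together with contents $u_i$ for the registers. Its \emph{size} is $\size W=1+\sum|u_i|$. An edge $e$ leaving this vertex may be crossed if every register it locks contains $1$, and then $u_i$ becomes $u_i\lambda_i(e)$. A \emph{computation} is a sequence of such steps. Its \emph{history} is the underlying path in $\Theta$, and it is \emph{reduced} if this path has no backtracks. Deleting a backtrack from a computation leaves a computation with the same ends.

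A \emph{pass} for two registers $A,B$ is a vertex with exactly two non-loop edges, one locking $A$ and the other locking $B$, such that every nonempty reduced word in the loops at the vertex writes nontrivially on both registers. A \emph{run} is a maximal sequence of these loops in a history. From the definition:
\begin{equation}\label{noturn}
\text{a reduced computation never enters and leaves a pass by the same edge.}
\end{equation}

\section{Machine constructions}\label{sec:machines}

The first subsection is used for Theorem B, and the other two for Theorem A.

\subsection*{Machines with two counters}
An \emph{arithmetic graph} is a finite connected oriented graph whose edges have labels $qy+c\to py+c'$, with integer coefficients and $p,q\geq1$. It acts on a single integer: the edge takes $qy+c$ to $py+c'$ for any $y\in\Z$, and its reverse undoes this. We require a base vertex carrying an \emph{idle} loop $y\to y$.

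\begin{lemma}\label{arith}
Let $\gamma\geq1$ be computable in linear space. There are an arithmetic graph and an integer $\rho\geq2$ such that:
\begin{enumerate}
\item if $x$ and $x'$ occur in one computation, then $|x'|\lesssim|x|^\gamma$;
\item for large $j$, some reduced computation from the base vertex to itself, avoiding the idle loop, takes $\rho^j$ to a number $\asymp\rho^{j\gamma}$, through positive values whose sum is $\lesssim\rho^{j\gamma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma=1$ the idle loop alone suffices. Let $\gamma>1$. We use Minsky's coding of several counters by one \cite{Mi}. There will be \emph{boxes} $R,W_1,\dots,W_c$ of the first class and $M,M',H$ of the second class, with pairwise coprime integers $p_\nu\geq 2$ assigned to them. Write $x\neq0$ as $x_0\prod p_\nu^{n_\nu}$ with $x_0$ divisible by no $p_\nu$, and say that box $\nu$ holds $n_\nu$ \emph{tokens}. Finitely many parallel edges can move or create a token, subject to any condition on which boxes are empty. Such edges multiply $x$ by positive rationals, so they never alter $0$. Let $j$ and $i$ be the total numbers of tokens in the first and second classes.

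By Bertrand's postulate we may choose odd primes $p_M<p_{M'}<p_H\leq p_M^\gamma$. Put $\theta=(\gamma-1)/\log_2p_H$. For a large integer $\Lambda$, let $\rho=p_R=2^\Lambda>p_H$, and assign to $W_1,\dots,W_c$ distinct primes between $2^\Lambda$ and $2^{\Lambda+c}$.

We need a deterministic automaton which starts with all tokens in $R$ and $M$, moves them within their classes without using $H$, and puts them back if it accepts. It should accept only if $i\leq\theta\Lambda j$. For large $j$, it should accept in time polynomial in $j$ whenever $i\leq\theta\Lambda j-1$. A Turing machine can make this comparison in space $O(\log j)$, with a constant independent of $\Lambda$ once $j\geq\Lambda$. It can therefore be simulated by a fixed number of counters of size $O(\sqrt j)$ \cite{FMR}. Our automaton sets half of the $j$ tokens aside as unary input and uses the rest for these counters. It reads $i$ by moving $M$ to $M'$, and rejects if it runs short of tokens. In particular $c$ is independent of $\Lambda$. Since $1+\theta\log_2p_{M'}<\gamma$, we may fix $\Lambda$ with
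\begin{equation}\label{slack}
\Lambda+c+\theta\Lambda\log_2p_{M'}\ <\ \gamma\Lambda .
\end{equation}

At the base vertex, attach loops that move a token from $M$ to $H$, provided all the boxes $W_\nu$ are empty. Also attach a circuit which checks that all tokens lie in $R$ and $M$, runs the automaton, and returns from the accepting state to the base vertex while creating a token in $M$. Every edge of this circuit requires $H$ to be empty.

Consider a computation, and delete its idle steps. The numbers $x_0$ and $j$ are constant. Within each class, every $p_\nu$ is at most the $\gamma$th power of the smallest one. Hence (1) holds if $i$ takes at most two values. Otherwise let $i_0+1$ be the largest value of $i$. While $i=i_0$, the computation travels between an initial configuration of the automaton and its accepting state. It may use backward steps, but the automaton is deterministic, so acceptance is invariant under steps in either direction. Thus $i\leq\theta\Lambda j+1$ throughout. At every moment either $H$ or all the $W_\nu$ are empty. By \eqref{slack} and the definition of $\theta$,
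\[
\log_2|x'/x_0|\ \leq\ \max\{\Lambda j+i\log_2p_H,\ (\Lambda+c)j+i\log_2p_{M'}\}\ \leq\ \gamma\Lambda j+O(1).
\]
Since $\log_2|x/x_0|\geq\Lambda j$, this proves (1).

For (2), go around the circuit $\lfloor\theta\Lambda j\rfloor$ times and then move all tokens from $M$ to $H$. The first stage has polynomially many steps in $j$, and by \eqref{slack} its values are exponentially smaller than $\rho^{j\gamma}$. The second stage is an increasing geometric progression with last term $\asymp\rho^{j\gamma}$.
\end{proof}

Convert this graph to a machine $\M_\gamma$ with two infinite cyclic registers $A,B$, whose contents $(a,b)$ are written additively. Replace the edge $qy+c\to py+c'$ by a path $e_1e_2e_3$. The edges $e_1,e_3$ lock $B$ and write $-c,c'$ on $A$. The edge $e_2$ locks $A$ and writes nothing. The two interior vertices are passes with one loop each, writing $(-q,1)$ and $(p,-1)$ respectively.

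\begin{corollary}\label{twocounter}
In a reduced computation of $\M_\gamma$ whose ends have size at most $s$, all sizes are $\lesssim s^\gamma$.
\end{corollary}

\begin{proof}
By \eqref{noturn}, the computation crosses whole paths $e_1e_2e_3$, except for a partial crossing at each end. The whole crossings form a computation of the arithmetic graph. Size is convex along a run, and if one end of a run adjoins a lock, the size there is $\lesssim$ the size at the other end. Now apply Lemma \ref{arith}(1).
\end{proof}

\subsection*{Slowing a machine down}
A machine has \emph{property $P_d$} if, in every reduced computation of length $t$ whose ends have size at most $s$, all sizes are $\lesssim s+t^{1/d}$. Every machine has $P_1$.

Let $\M$ have registers $A_1,\dots,A_r$, with $r\geq1$, and let $\Ee$ be a set of its edges. The \emph{slowdown} of $\M$ along $\Ee$ has an extra register $B_i$, the \emph{twin} of $A_i$, with the same free group. Edges outside $\Ee$ are kept, and lock all twins. Each $e\in\Ee$ is replaced by a \emph{gadget}, built on a path $f_0f_1\cdots f_{2r}$ as follows.
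\begin{itemize}
\item The edge $f_{2i-1}$ locks $A_i$, and every $f_{2i}$ locks all twins.
\item The \emph{principal} edge $f_0$ also writes and locks as $e$ did. The other $f_i$ write nothing.
\item At each end of $f_{2i-1}$ there is a loop for every basis letter $y$ of $A_i$, writing $y$ on both $A_i$ and $B_i$. These two vertices are passes.
\end{itemize}
In a complete crossing, the pair $(A_i,B_i)$ goes from $(u_i,1)$ to $(1,u_i^{-1})$ and back, in $2|u_i|$ loop steps and at constant size. The slowdown is \emph{full} if $\Ee$ contains every edge.

The \emph{shadow} of a configuration with contents $a_i,b_i$ is the configuration of $\M$ with contents $a_ib_i^{-1}$. Here interior vertices of the gadget of $e$ are sent to the terminal vertex of $e$. Taking shadows does not increase size.

\begin{lemma}\label{slow}
Let $\M'$ be the slowdown of $\M$ along $\Ee$.
\begin{enumerate}
\item A step of $\M$ along $\Ee$, between configurations of size at most $\mu$, is realized in $\M'$ by $\lesssim\mu$ steps at size at most $\mu$.
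\item The shadow of a computation is a computation. If the original is reduced then so is the shadow, and each step of the shadow along $\Ee$, except the first and last such steps, comes from a complete crossing of a gadget. This crossing takes at least $\max\{3,\mu\}$ steps if both ends of the shadow step have size at least $\mu$.
\item If the slowdown is full and $\M$ has $P_d$, then $\M'$ has $P_{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is clear. The shadow changes only at principal edges and kept edges, where all twins are trivial. By \eqref{noturn}, deleting the new loops from a reduced history leaves a reduced path in a subdivision of the graph of $\M$. This gives (2).

For (3), take a reduced computation of length $t$ with ends of size at most $s$. Let $\mu$ be the largest size in its shadow. The content $b_i$ changes only along runs, where $|b_i|$ is convex, and $|b_i|\leq|a_ib_i^{-1}|$ at any lock of $A_i$ or $B_i$. Hence all sizes are $\lesssim s+\mu$.

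Let $C\geq1$ be the constant in $P_d$, and let $\eta=1/(4C)$. We may assume that $\eta\mu$ exceeds $s$ and also exceeds the largest change of size in one step of $\M$. Then the shadow has a subcomputation which attains size $\mu$, has all sizes at least $\eta\mu$, and has ends of size at most $2\eta\mu$. By $P_d$ its length is at least $(\mu/2C)^d$. For large $\mu$, statement (2) gives $t\gtrsim\mu^{d+1}$.
\end{proof}

\subsection*{Programs}
A \emph{program} on finitely generated free groups $F_1,\dots,F_r$ is a finite set of \emph{moves}. A move $e$ consists of an element $\lambda(e)$ and a subset $\Ll_e$, its \emph{guard}, of $F_1\times\dots\times F_r$. The graph $\Gg$ of the program has this product as its vertex set, with an edge labeled $e$ from $u$ to $u\lambda(e)$ for each $u\in\Ll_e$. Put $\size u=1+\sum|u_i|$. The program has \emph{degree $\kappa$} if every guard is accepted by a nondeterministic Turing machine in time $O(\size u^\kappa)$.

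To check guards we use the following case of \cite[Theorem 1.1]{BORS}.

\begin{theorem}\label{bors}
A finitely generated group whose word problem is accepted in nondeterministic time $O(n^\kappa)$, $\kappa\geq1$, embeds in a finitely presented group with Dehn function $\preceq x^{8\kappa+2}$.
\end{theorem}

\begin{proposition}\label{compile}
Given $\kappa$ and $d$, there is $D_0$ with the following property. For every program of degree $\kappa$ and every integer $D\geq D_0$, there is a machine $\N$ which is a full slowdown and has $P_d$. It has one \emph{marked} edge for each move, and for each vertex $u$ of $\Gg$ it has a configuration $W_u$ of size $\size u$ at a fixed base vertex. Each configuration $W$ determines a vertex $\widehat W$ of $\Gg$, with $\size{\widehat W}\leq\size W$ and $\widehat{W_u}=u$. Moreover:
\begin{enumerate}
\item in any computation, either the marked steps cross a single edge back and forth, or $\widehat W$ follows a path in $\Gg$ labeled by the marked steps;
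\item if a move $e$ joins $u$ to $u'$, then $W_u$ is joined to $W_{u'}$ by a computation of length $\lesssim\size u^D$ whose only marked step is $e$;
\item a reduced computation with $N\geq3$ marked steps, along which $\size{\widehat W}\geq m$, has length $\gtrsim Nm^D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first build a \emph{test} for a guard $\Ll$. In $\Phi=F_1*\dots*F_r*\langle c\rangle$, put $c_u=(u_1\cdots u_r)^{-1}c\,(u_1\cdots u_r)$ and $H=\langle c_u\mid u\in\Ll\rangle$. The conjugates of $c$ by elements of $F_1*\dots*F_r$ form a free basis of its normal closure. So $c_u\in H$ if and only if $u\in\Ll$, and membership in $H$ can be verified by rewriting in this basis and testing each letter.

Let $\Phi*_H\Phi'$ be the double. A word in it is trivial exactly when it can be emptied by free reduction and by transferring syllables that lie in $H$ to the other factor. These operations do not increase length, and linearly many suffice. By Theorem \ref{bors}, the double embeds in a finitely presented group $Q$ with a polynomial isoperimetric inequality whose degree depends only on $\kappa$. Choose a finite presentation of $Q$ whose generating set $Y$ contains the bases of $\Phi$ and $\Phi'$. Note that $c_u=c'_u$ in $Q$ if and only if $u\in\Ll$.

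The test uses registers $A_i$ with values in $F_i$, twins $B_i$, and registers $C,C'$ with values in $F(Y)$. It is built on a path with $2r+1$ interior vertices, whose first and last edges lock $C$, $C'$ and all twins. The first $2r$ interior vertices are passes, like those in a gadget. They empty $A_r,\dots,A_1$ into their twins and then refill $A_1,\dots,A_r$. Each of their loops also writes its letter on $C$ and the primed letter on $C'$. The edge between the $r$th and $(r+1)$st passes writes $(c,c')$ on $(C,C')$. At the last interior vertex there are loops writing $(y,y)$ for each $y\in Y$, and $(R,1)$ for each relator $R$ of $Q$. These pairs generate Mihailova's subgroup of all pairs that are equal in $Q$ \cite{Mih}.

Every step of the test preserves each $a_ib_i^{-1}$. By \eqref{noturn}, a reduced computation entering with contents $u$ reaches the last interior vertex with $(c_u,c'_u)$ in $(C,C')$; if it turns back there, it returns to the entrance. Thus the test can be crossed, in either direction, if and only if $u\in\Ll$. In that case, expressing $c_u(c'_u)^{-1}$ as a product of conjugates of relators gives a crossing of length $\lesssim\size u^{\kappa'}$, where $\kappa'\geq 1$ depends only on $\kappa$.

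Now form a machine $\N_0$ with a base vertex and one circuit for each move $e$. The circuit consists of a test for $\Ll_e$, a marked edge, and a test for $\Ll_e\lambda(e)$. The marked edge writes $\lambda(e)$ on the $A_i$ and locks the twins. Each test has its own registers $C,C'$. Slow $\N_0$ down $D-d$ times along the marked edges and all edges descended from them. Then take $d$ full slowdowns to obtain $\N$, which has $P_d$ by Lemma \ref{slow}(3). At each stage the mark passes to the principal edge. Let $W_u$ have $u$ in the registers $A_i$ and $1$ elsewhere. Let $\widehat W$ be the tuple $(a_ib_i^{-1})$ of the iterated shadow of $W$ in $\N_0$.

If a computation of $\N_0$ avoids the base vertex, it stays inside one circuit and the first alternative in (1) holds. If it visits the base vertex, then each marked step is connected to that vertex through one of the two adjacent tests, so its guard is satisfied. This proves (1).

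By Lemma \ref{slow}(1), going once around a circuit takes $\lesssim\size u^D+\size u^{\kappa'(d+1)}$ steps of $\N$. This gives (2), with $D_0=\kappa'(d+1)$.

For (3), let $N_j$ count the steps along descendants of marked edges in the shadow at stage $j$. Lemma \ref{slow}(2) gives $N_{j+1}\geq(N_j-2)\max\{3,m\}$. Hence $N_j\geq3$ and $N_{j+1}\geq N_jm/3$ for all $j<D$.
\end{proof}

\section{Group-theoretic constructions}\label{sec:groups}

\subsection*{Rooms and chains}
Fix a finite connected oriented graph $\Theta$. Let $K$ be a group with a finite presentation on generators $Y$. For each edge $e$, choose an automorphism $\phi_e$ of $K$ and a subset $Y_e\subset Y$, with $Y_e=Y$ unless $K$ is free on $Y$. The associated \emph{room} $E$ is obtained from $\Theta$ by attaching a copy of the presentation complex of $K$ at each vertex, called a \emph{fibre}, and a $2$--cell $e^{-1}ye=\phi_e(y)$ for each $e$ and $y\in Y_e$. Thus $\pi_1E$ is the fundamental group of a graph of groups with vertex groups $K$. A \emph{section} is a map $\Theta\to E$ that fixes vertices and sends each $e$ to $e$ followed by a word in $Y$. The inclusion is the \emph{flat} section.

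A \emph{chain} $X$ is formed from a finite sequence of rooms over $\Theta$ by joining each to the next with a \emph{tube} $\Theta\times[0,1]$, attached by sections. It is a finite complex which projects to $\Theta$. So $\pi_1X$ is a finitely presented iterated amalgam of the groups $\pi_1E$, and each edge group is a retract of $\pi_1X$.

\subsection*{The groups $O_k$}
We need free-by-cyclic groups with polynomially distorted fibre, of the kind used in \cite{BRS,BS}.

\begin{lemma}\label{Ok}
For each $k\geq1$ there is a group $O_k=K_k\rtimes\langle t_k\rangle$, with $K_k$ free of finite rank, and a basis element $\zeta_k$ of $K_k$, such that:
\begin{enumerate}
\item $H_k=\langle t_k,\zeta_k\rangle$ is free of rank two and is a retract of $O_k$;
\item $|u|_{K_k}\lesssim|u|_{O_k}^k$ for $u\in K_k$, and $|t_k^{-j}\zeta_kt_k^j|_{K_k}\gtrsim j^k$ for $j\geq0$;
\item $O_k$ is the fundamental group of a compact non-positively curved square complex $Y_k$, in which $t_k$ and $\zeta_k$ are locally geodesic edge loops, and $\zeta_k$ is a single edge not traversed by $t_k$.
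\end{enumerate}
\end{lemma}

\begin{proof}
Let $O_1=F(t_1,\zeta_1)\times\langle s\rangle$ and $K_1=\langle t_1s^{-1},\zeta_1\rangle$, with $Y_1$ the product of a rose and a circle. Define
\[
O_{k+1}=O_k*_{\langle t_k\rangle}\bigl(\langle t_k\rangle\times F(c,\zeta_{k+1})\bigr),\qquad t_{k+1}=c\,\zeta_k ,
\]
and let $K_{k+1}=K_k*F(b,\zeta_{k+1})$, where $b=t_k^{-1}c$. For (1), kill $O_k$ and send $c$ to $t_{k+1}$.

An element of $K_{k+1}$ of length $n$ in $O_{k+1}$ is a product of $\lesssim n$ conjugates $t_k^{-j}yt_k^j$ of basis letters and their inverses, with $|j|\lesssim n$. Each has length $\lesssim n^k$ in $K_{k+1}$. Also $t_{k+1}^j=t_k^jw$, where $w=\prod_{i=j-1}^{0}b\,(t_k^{-i}\zeta_kt_k^i)$ has length $\gtrsim j^{k+1}$. Since $t_{k+1}^{-j}\zeta_{k+1}t_{k+1}^j=w^{-1}\zeta_{k+1}w$, statement (2) follows.

To obtain $Y_{k+1}$, attach the product of a circle and a rose to $Y_k$ along $t_k$. In a link, each new vertex is joined only to two distinct non-adjacent directions of $t_k$, so the link condition persists. These directions do not belong to $\zeta_k$. Therefore $c\,\zeta_k$ is locally geodesic, as is $\zeta_{k+1}$.
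\end{proof}

\subsection*{The groups $S_{\gamma,k}$}
Let $\Theta$ be the graph of $\M_\gamma$. Write $O_A,K_A,t_A,\zeta_A$ for the data of $O_k$, and $O_B,K_B,t_B,\zeta_B$ for the data of a separate copy of $O_1$. The room $E_A$ has fibre group $K_A$ and
\[
\phi_e(u)=t_A^{-\lambda_A(e)}\,u\,t_A^{\lambda_A(e)} .
\]
The set $Y_e$ is $\{\zeta_A\}$ if $e$ locks $A$, and the whole basis otherwise. Define $E_B$ in the same way. Join the two rooms by a tube along their flat sections, and let $S_{\gamma,k}$ be the fundamental group.

\subsection*{The groups $S_{\N,O}$}
Let $\N$ be a full slowdown, with graph $\Theta$ and registers listed as $A_1,B_1,\dots,A_r,B_r$. Let $O$ be a finitely presented group. Suppose each edge $e$ has an \emph{output} $o(e)$, a word of length at most one in the generators of $O$, which is empty when $e$ is a loop. Extend $o$ multiplicatively to paths. Define rooms as follows.
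\begin{itemize}
\item $E_0$ has fibre group $O*\langle\zeta\rangle$, with $Y_e=Y$ and $\phi_e(u)=o(e)^{-1}u\,o(e)$.
\item For $1\leq i\leq2r$, the fibre group of $E_i$ is the free group of the $i$th register, and $\phi_e$ is the identity. The set $Y_e$ is empty if $e$ locks this register, and is the whole basis otherwise.
\item $E_{2r+1}=\Theta\times S^1$, with fibre group $\langle\zeta'\rangle$.
\end{itemize}
The tube between the rooms of $A_i$ and $B_i$ is called \emph{active}. At each end it is attached by $e\mapsto e\lambda(e)$, where $\lambda(e)$ is what $e$ writes on the register at that end. All other tubes are attached by flat sections. Let $S_{\N,O}$ be the fundamental group of this chain. Note that $\pi_1E_0\cong(O*\Z)\times\pi_1\Theta$. Every other $\pi_1E_i$ is a free product of direct products of free groups.

For a configuration $W$ with contents $a_i,b_i$, let $\eta_W$ be the path from $E_0$ to $E_{2r+1}$, lying over the vertex of $W$, which crosses each tube once and reads $a_1,b_1^{-1},\dots,a_r,b_r^{-1}$ in the intervening fibres. The loop $Z_W=\zeta\,\eta_W\,\zeta'\,\eta_W^{-1}$ has length $\asymp\size W$. If $h$ is the history of a computation from $W$ to $W'$, regarded as a path in $E_0$, then checking one step at a time gives the homotopy
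\begin{equation}\label{conj}
h^{-1}Z_W\,h\ =\ \bigl(o(h)^{-1}\zeta\,o(h)\bigr)\,\eta_{W'}\,\zeta'\,\eta_{W'}^{-1}.
\end{equation}

\section{Embedding results}\label{sec:embed}

Let $\Cc$ be the class of subgroups of fundamental groups of compact locally CAT(0) spaces. Let $\Rr\subset\Cc$ be the class of subgroups of finitely generated right-angled Artin groups. Both are closed under direct products.

\subsection*{Amalgams over retracts}
If $C$ is a retract of both $A$ and $B$, then $A*_CB$ has retractions $\rho_A,\rho_B,\rho_C$ onto $A,B,C$, with $\rho_A(B)=\rho_B(A)=C$. These maps are a standard tool; see for instance \cite[Section 6]{Min}.

\begin{lemma}\label{cat0}
If $A,B\in\Cc$ and $C$ is a retract of both, then $A*_CB\in\Cc$.
\end{lemma}

\begin{proof}
Embed $A\times B$ in $\Gamma=\pi_1Z$, with $Z$ compact and locally CAT(0). The map $\phi=(\rho_A,\rho_B)\colon A*_CB\to\Gamma$ is injective on $A$ and on $B$. Let $\psi=(\phi,\phi\rho_C)$, a homomorphism to $\Gamma\times\Gamma$. For $g\in A\cup B$, the element $\psi(g)$ lies in the diagonal $\Delta$ if and only if $g=\rho_C(g)$, that is, $g\in C$.

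Use $\psi$ to map $A$ to the first factor of $(\Gamma\times\Gamma)*_\Delta(\Gamma\times\Gamma)$, and $B$ to the second. Reduced words go to reduced words, so this embeds $A*_CB$. The target is the fundamental group of two copies of $Z\times Z$ joined by a tube along their diagonals. This space is locally CAT(0) by \cite[II.11.13]{BH}.
\end{proof}

\begin{corollary}\label{embedA}
If $O\in\Cc$, then $S_{\N,O}\in\Cc$. \qed
\end{corollary}

For $\Rr$ an extra condition is needed. A \emph{standard} subgroup of a right-angled Artin group is one generated by some of the standard generators. Call a subgroup of $A$ \emph{visible} if it is the preimage of a standard subgroup under a homomorphism from $A$ to a finitely generated right-angled Artin group. Preimages and finite intersections of visible subgroups are visible. Consequently, a visible retract of a visible retract is a visible retract.

\begin{lemma}\label{raag}
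Suppose $C$ is a visible retract of $A\in\Rr$ and of $B\in\Rr$. Then $A*_CB\in\Rr$. If $H\supset C$ is a visible retract of $A$, then $H*_CB$ is a visible retract of $A*_CB$.
\end{lemma}

\begin{proof}
Compose the given homomorphisms and embeddings with $\rho_A$ or $\rho_B$, and take their product. We obtain a map $\psi$ from $A*_CB$ to a right-angled Artin group $R$, injective on $A$ and on $B$, and standard subgroups $P\subset P'$ with
\[
\psi^{-1}(P)=\rho_A^{-1}(C)\cap\rho_B^{-1}(C),\qquad\psi^{-1}(P')=\rho_A^{-1}(H).
\]
The first of these meets both $A$ and $B$ in $C$. As in Lemma \ref{cat0}, $A*_CB$ embeds in $R*_PR$, which is a right-angled Artin group. By normal forms, the preimage of its standard subgroup $P'*_PR$ is $H*_CB$. Finally, the retraction $A\to H$ extends by the identity on $B$.
\end{proof}

\begin{corollary}\label{Okraag}
$O_k\in\Rr$, and $H_k$ is a visible retract of $O_k$.
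\end{corollary}

\begin{proof}
This is clear for $k=1$. Given the statement for $k$, Lemma \ref{raag} shows that $O_{k+1}\in\Rr$, with visible retract $H_k*_{\langle t_k\rangle}(\langle t_k\rangle\times F(c,\zeta_{k+1}))$. The latter is a right-angled Artin group, and $H_{k+1}$ is a free factor of its standard subgroup $F(\zeta_k,c,\zeta_{k+1})$.
\end{proof}

\subsection*{The $3$--dimensional group}

\begin{theorem}\label{embedB}
$S_{\gamma,k}$ embeds in a group $G\in\Rr$ which is the fundamental group of a compact non-positively curved cube complex of dimension $3$.
\end{theorem}

\begin{proof}
Every non-loop edge of $\M_\gamma$ locks exactly one register. Let $F_A$ and $F_B$ be the free groups on the edges locking $A$ and $B$ respectively. Put
\[
G_A=\bigl(O_A\times(\langle t_B\rangle*F_B)\bigr)*_{\langle\zeta_A,t_B\rangle}\bigl(\langle\zeta_A,t_B\rangle\times F_A\bigr),
\]
and define $G_B$ symmetrically. Let $P$ be the right-angled Artin group generated by $t_A,t_B,F_A,F_B$, in which $t_A$ commutes with $t_B$ and $F_B$, and $t_B$ commutes with $F_A$.

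By Lemma \ref{raag} and Corollary \ref{Okraag}, $G_A\in\Rr$, and replacing $O_A$ by $\langle t_A,\zeta_A\rangle$ gives a visible retract of $G_A$. This retract is a right-angled Artin group with $P$ as a standard subgroup. Thus $P$ is a visible retract of $G_A$, and likewise of $G_B$. Hence $G=G_A*_PG_B$ lies in $\Rr$.

Realize $O_A$ by the complex of Lemma \ref{Ok}(3), the elements $t_A,t_B$ by their edge loops, and $F_A,F_B$ by roses. Then $G_A$ is realized by two $3$--dimensional products glued along a locally convex torus. The group $P$ is realized by a square complex $Z$, consisting of the torus $t_A\times t_B$ and one further torus for each locking edge. The natural map from $Z$ to the complex for $G_A$ embeds links as full subcomplexes. Indeed, the directions of $F_A$ are adjacent only to those of $\zeta_A$ and $t_B$, and $t_A$ does not traverse $\zeta_A$. The same holds for $G_B$. Joining the two complexes by $Z\times[0,1]$ gives a non-positively curved cube complex of dimension $3$ for $G$.

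Define $\psi$ on edge paths of $E_A$, with values in $G_A$, as follows. It is the identity on $K_A$. It sends a loop $\theta$ of $\Theta$ to $t_A^{\lambda_A(\theta)}t_B^{\lambda_B(\theta)}$, and a locking edge $e$ to $e\,t_A^{\lambda_A(e)}t_B^{\lambda_B(e)}$. This respects the $2$--cells. The same formulas apply to $E_B$, and the two maps agree on $\Theta$. By symmetry and normal forms, it suffices to show that $\psi$ is injective on $\pi_1E_A$ and that $\psi^{-1}(P)=\pi_1\Theta$.

Regard $E_A$ as a graph of groups whose edges are the locking edges. Its vertex groups are $K_A$ or $K_A\rtimes\langle\theta\rangle$, and $\psi$ embeds them in $O_A\times\langle t_B\rangle$. The group $G_A$ is a multiple HNN extension of $O_A\times\langle t_B\rangle$, in which $e$ centralizes a subgroup $C_e$. If $e$ locks $B$, then $C_e=O_A$ and the edge group in $E_A$ is $K_e=K_A$. If $e$ locks $A$, then $C_e=\langle\zeta_A,t_B\rangle$ and $K_e=\langle\zeta_A\rangle$. In both cases $\psi(e)\in eC_e$. Since $\theta$ writes nontrivially on both registers, for $u\in K_A$ we have
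\begin{align*}
\psi(\theta^iu)\in C_e\ &\Longleftrightarrow\ i=0\text{ and }u\in K_e,\\
\psi(\theta^iu)\in\langle t_A,t_B\rangle\,C_e\ &\Longleftrightarrow\ u\in K_e .
\end{align*}
(At a vertex with no loop, omit $\theta$.) The first line and Britton's lemma give injectivity. Suppose a reduced path $\theta^iu\,e\cdots$ maps into $P$. Comparing normal forms, the second line gives $u\in K_e$. Push $u$ across $e$, delete $\theta^ie$, and repeat. When no locking edge remains, we have $\psi(\theta^iu)\in\langle t_A,t_B\rangle$, which forces $u=1$. So the path is homotopic into $\Theta$.
\end{proof}

\section{Ladders}\label{sec:ladders}

Let $X$ be a chain over $\Theta$, let $T$ be the universal cover of $\Theta$, and let $\pi\colon\widetilde X\to T$ be the projection. Lifts of rooms and fibres are again called rooms and fibres. A lift $T\times[0,1]$ of a tube is a \emph{wall}, and its edges $\{v\}\times[0,1]$ are \emph{doors}. Rooms and walls are the vertices and edges of the Bass--Serre tree. A \emph{rung} is the path along one side of a wall lying over a geodesic of $T$. Its length is comparable to the length of that geodesic, and so is the area needed to move it across the wall.

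A $2$--cell outside the fibres has exactly two edges that project to edges of $T$, and both lie over the same edge $e$. Sequences of these cells, joined along such edges, are \emph{corridors over $e$}.

\subsection*{Faces and contents}
A \emph{ladder} is a pair of edge paths $\sigma^-,\sigma^+$, its \emph{rails}, which begin and end with doors and cross the same sequence of distinct walls. In the room between two consecutive walls, the rails and two rungs form a loop, called a \emph{face}. The face is \emph{folded} if its two walls are lifts of the same tube. The \emph{boundary} of the ladder is formed by the rails and the two outermost rungs. If the subtrees $\pi(\sigma^-)$ and $\pi(\sigma^+)$ are disjoint, the geodesic $h$ joining them is the \emph{bridge}. We also view $h$ as a reduced path in $\Theta$.

Let $\ell$ be the total length of the rails. If there is no bridge, every face has length $\lesssim\ell$. If there is one, every face consists of two rungs over $h$ and two paths of length $\lesssim\ell$, which we call its \emph{caps}.

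\begin{lemma}\label{content}
For each edge $e$ of $h$, the two edges of a face lying over $e$ are equal or are joined by a corridor in the room. Hence, for each vertex $v$ of $h$, the two doors over $v$ meet the room in a single fibre, at vertices differing by an element $u(v)$ of the fibre group. If the face is folded, then $u(v)\neq1$.
\end{lemma}

We call $u(v)$ the \emph{content} of the face at $v$.

\begin{proof}
The room is simply connected, so it is separated by each component of the preimage of the midpoint of $e$. The face crosses this preimage exactly twice, hence both times in the same component. Distinct lifts of one tube have disjoint doors, which gives the last statement.
\end{proof}

\subsection*{Area bounds}

\begin{proposition}\label{lower}
The area of the boundary of a ladder is at least
\[
\sum_{\text{\rm faces}}\ \sum_{e\subset h}\ \min_{v\in e}|u(v)|,
\]
where $v$ ranges over the two ends of $e$ and lengths are taken in the fibre groups.
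\end{proposition}

\begin{proof}
The boundary has exactly two edges over each $e\subset h$, so in any van Kampen diagram a corridor joins them. Its image in $\widetilde X$ crosses all walls of the ladder. A wall has only one $2$--cell over $e$. So after closed loops are deleted, the image crosses each wall of the ladder once, and crosses no other wall. Between consecutive walls, it spells a word for the content at the initial vertex of $e$, with one letter per cell. Corridors over different edges share no cells.
\end{proof}

\begin{proposition}\label{upper}
Let $\alpha\geq2$, and suppose every room has Dehn function $\preceq x^\alpha$. Suppose there is $j$ such that, whenever a ladder has $2j+1$ faces, rails of total length $\ell\leq n$, and rungs of length at most $n$, its middle face has area $\lesssim\ell n^{\alpha-1}$. Then $\pi_1X$ has Dehn function $\preceq x^\alpha$.
\end{proposition}

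Ladders with no bridge satisfy the hypothesis automatically.

\begin{proof}
An \emph{excursion} is a path that begins and ends with doors of one wall, and does not otherwise cross that wall. Let $f(n)$ be the largest area of a loop formed by an excursion of length at most $n$ and the rung joining its ends. Every loop is a concatenation of excursions and edges of a single room, so it suffices to prove $f(n)\lesssim n^\alpha$.

Let $\sigma_0$ be an excursion of length at most $n$. Removing its two doors leaves a concatenation of excursions and edges of a room. If there are any excursions, let $\sigma_1$ be a longest one. Continue in this way to obtain $\sigma_0\supset\sigma_1\supset\dots\supset\sigma_s$. The excursions passed over are disjoint, and their lengths $n_i$ are at most $n/2$. Replace them by rungs, at a cost of at most $\sum f(n_i)$.

What remains is a ladder with rails and rungs of length $\lesssim n$, closed off by one loop of length $\lesssim n$ in a room. Crossing its walls costs $\lesssim n^2$. The final loop, and the first $j$ and last $j$ faces, cost $\lesssim n^\alpha$. Every other face is the middle one of $2j+1$ consecutive faces. The rail lengths of these smaller ladders have sum $\lesssim n$, so these faces also cost $\lesssim n^\alpha$ in total. The area is therefore at most $Cn^\alpha+\sum f(n_i)$ for a fixed $C$. Since $\sum n_i^\alpha\leq n^\alpha/2$, induction gives $f(n)\leq2Cn^\alpha$.
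\end{proof}

\section{The Dehn function of $S_{\gamma,k}$}\label{sec:B}

\begin{theorem}\label{dehnB}
The Dehn function of $S_{\gamma,k}$ is $x^\alpha$, where $\alpha=k+2-1/\gamma$.
\end{theorem}

\begin{proof}
\emph{Area in a room.} Sending $e$ to $t_A^{\lambda_A(e)}$ maps paths in $E_A$ to $O_A$ and respects the $2$--cells. Consider a path of length $n$ in $\widetilde E_A$ with both ends in one fibre. By Britton's lemma its edges over $\Theta$ can be removed in pairs. Each pair encloses an element of $K_A$ of length $\lesssim n$ in $O_A$, so removing it costs $\lesssim n^k$ by Lemma \ref{Ok}(2). Thus the path can be converted to a reduced word in the fibre at cost $\lesssim n^{k+1}$. The same holds in $E_B$. In particular the rooms have Dehn function $\preceq x^{k+1}\preceq x^\alpha$.

\emph{The upper bound.} We apply Proposition \ref{upper} with $j=1$. Take a ladder with three faces and bridge $h$. All faces are folded, and the middle face and its neighbor lie in rooms of different types. Let $\mu$ be the largest length of a content of these two faces, measured in $O_A$ or $O_B$. At the ends of $h$ these lengths are $\lesssim\ell$, so $\mu\lesssim n$. We claim that $\mu\lesssim\ell^\gamma$.

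Suppose some edge of $h$ locks $A$. By Lemma \ref{content}, the content in $E_A$ at that edge is $\zeta_A^i$ with $i\neq0$. At any vertex $v$ it is then $t_A^{-a(v)}\zeta_A^i\,t_A^{a(v)}$, where $a(v)$ is the total written on $A$ between that edge and $v$. Since $\langle t_A,\zeta_A\rangle$ is a free retract of $O_A$, we have $a=0$ at every lock of $A$, and $|a|\lesssim\ell$ at the ends of $h$. If some edge locks $B$, we obtain a function $b$ in the same way. There are three cases.
\begin{itemize}
\item Both registers are locked along $h$. Then $(a,b)$ is a reduced computation of $\M_\gamma$, and the claim follows from Corollary \ref{twocounter}.
\item Exactly one register is locked. No run can lie between two of its locks, and a run at an end of $h$ has length $\lesssim\ell$. The edges locking one register form a forest, so $|h|\lesssim\ell$ and $\mu\lesssim\ell$.
\item Neither is locked, so $h$ is a single run. The length of $t_A^{-i}u\,t_A^i$ in $O_A$ is comparable to the displacement of $u$ at the $i$th orbit point on the axis of $t_A$. This is convex in $i$, by Lemma \ref{Ok}(3). The same holds in $O_B$, so $\mu\lesssim\ell$.
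\end{itemize}
This proves the claim. Convert the caps to words in the fibres, and fill the rest of the middle face with one corridor for each edge of $h$. Since $\mu^k=\mu^{1/\gamma}\mu^{k-1/\gamma}$, the area is
\[
\lesssim\ \ell^{k+1}+n\mu^k\ \lesssim\ \ell\,n^{k+1-1/\gamma}\ =\ \ell\,n^{\alpha-1}.
\]

\emph{The lower bound.} Let $x=\rho^j$, and let $n\asymp x^\gamma$ be the value reached in Lemma \ref{arith}(2). Start $\M_\gamma$ halfway around the idle loop, at $(a,b)=(0,x)$. Finish that loop, follow the computation from $x$ to $n$, and go around the idle loop. Then retrace the computation from $n$ to $x$, and go halfway around the idle loop to $(0,x)$. The history $h$ is reduced and has length $\lesssim n$, and $a\geq n/2$ along $\gtrsim n$ of its edges.

Form a ladder with bridge $h$ and $2\lceil n/x\rceil$ faces, whose contents are alternately $t_A^{-a}\zeta_At_A^a$ and $t_B^{-b}\zeta_Bt_B^b$. Its rails read the contents at the ends of $h$, which have lengths $1$ and $2x+1$. So its boundary has length $\lesssim n$. By Proposition \ref{lower} and Lemma \ref{Ok}(2), its area is $\gtrsim(n/x)\cdot n\cdot n^k\asymp n^\alpha$.
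\end{proof}

\begin{proof}[Proof of Theorem B]
Take $k=\lfloor\alpha\rfloor-1$ and $\gamma=1/(k+2-\alpha)$, and apply Theorems \ref{embedB} and \ref{dehnB}.
\end{proof}

\section{The Dehn function of $S_{\N,O}$}\label{sec:A}

\subsection*{Ladders and computations}
Consider a ladder with bridge $h$ in the chain for $S_{\N,O}$. Each room maps to its fibre, by sending $e$ to $o(e)$ in $E_0$ and to $1$ elsewhere. So the contents at the ends of $h$ have length $\lesssim\ell$.

In the room of a register, read the content of an unfolded face toward its active wall. By Lemma \ref{content}, this content is trivial at each lock of the register, and it changes by $u\mapsto u\lambda(e)$. If the face is folded, then $h$ contains no lock of the register. In that case the content changes by $u\mapsto\lambda(e)^{-1}u\lambda(e)$ when both walls are active, and is constant otherwise. In particular, the contents of $2r$ consecutive unfolded faces in copies of $E_1,\dots,E_{2r}$ form a computation of $\N$ with history $h$.

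\begin{lemma}\label{control}
Suppose $\N$ has $P_d$. Consider a ladder with $4r+1$ faces, rails of total length $\ell\leq n$, rungs of length at most $n$, and bridge $h$.
\begin{enumerate}
\item If the middle face is not in a copy of $E_0$, its area is $\lesssim\ell n^{1+1/d}$.
\item If it is in a copy of $E_0$, then either the outputs of subpaths of $h$ have uniformly bounded length in $O$, or $h$ is the history of a computation whose ends have size $\lesssim\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to show that the contents of the middle face have length $\lesssim\ell+n^{1/d}$, since the caps cost $\lesssim\ell^2$. We may assume that this face has an active wall, as otherwise its content is constant.

Suppose every register is locked somewhere along $h$. Then faces are folded only in copies of $E_0$ and $E_{2r+1}$. So the middle face belongs to, or adjoins, $2r$ faces whose contents form a computation. Both statements follow, using $P_d$.

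Suppose instead that some register is never locked along $h$. Every gadget has an edge locking it. Deleting these edges and all loops from $\Theta$ leaves a forest. So along any subpath of $h$, the non-loop edges have bounded total output, and they write a bounded total on each register. This gives (2).

For (1), let $a$ and $b$ be the contents on the two sides of the active wall, in the rooms of $A_i$ and $B_i$. Below, runs are those at passes for $A_i,B_i$; no other loops write on these registers. A run spells a reduced word, so $|a|$ and $|b|$ are convex along it, whether or not the faces are folded. We may therefore assume that $h$ is not a single run. Each end of a run is then an end of $h$, or adjoins a lock of $A_i$ or $B_i$.

Suppose neither face is folded. Then $ab^{-1}$ is unchanged by loops, and a non-loop edge multiplies it by what that edge writes on $A_i$. Hence $|ab^{-1}|\lesssim\ell$ throughout. It follows that $|b|\lesssim\ell$ at both ends of each run. Since $b$ is constant outside runs, $|a|,|b|\lesssim\ell$ everywhere.

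Suppose one face is folded. Its register is never locked, so each run adjoins a lock of the other register. If there is such a lock, the other face is unfolded and has trivial content there. Thus runs occur only at the ends of $h$, and they have length $\lesssim\ell$. Every initial segment of $h$ therefore writes elements of length $\lesssim\ell$ on $A_i$ and $B_i$. Again $|a|,|b|\lesssim\ell$.
\end{proof}

\begin{proposition}\label{translation}
Suppose $\N$ has $P_d$, and let $S=S_{\N,1}$ be defined using the trivial output group. Then $\delta_S\preceq x^{2+1/d}$. For every configuration $W$ at the base vertex and every $j\geq1$,
\[
|Z_W^j|_S\ \gtrsim\ j\,\min\{\size{W'}\mid W'\text{ is joined to }W\text{ by a computation}\}.
\]
\end{proposition}

\begin{proof}
Contents in $E_0$ are now constant, so the first statement follows from Lemma \ref{control} and Proposition \ref{upper}.

The lift of $Z_W^j$ crosses a sequence of distinct walls. Let $\sigma$ be any edge path with the same ends. Following $\sigma$, replace each excursion that one meets by a rung. This multiplies its length by at most a constant, and $\sigma$ now crosses just the same walls, once each. Each of the $j$ copies of $\eta_W$ forms a ladder with a subpath $\sigma'$ of $\sigma$, and these subpaths are disjoint.

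If this ladder has a bridge, its contents form a computation from $W$ to some $W'$. The caps at the far end have length $\lesssim|\sigma'|$, so $\size{W'}\lesssim|\sigma'|$. If it has no bridge, then $\pi(\sigma')$ contains the vertex $\pi(\eta_W)$. Its rungs then have length $\lesssim|\sigma'|$, so $\size W\lesssim|\sigma'|$. Summing over the $j$ subpaths completes the proof.
\end{proof}

\subsection*{The output group}
Fix a minimax number $\beta\in(0,1)$, with defining function $V$. Choose $d$ so that $\epsilon=1/d\leq\min\{\beta,1-\beta\}$. For a large integer $\Lambda$, to be fixed below, put
\[
q=\lfloor\Lambda\beta\rfloor-1,\qquad\gamma=\Lambda\beta-q\in[1,2),\qquad k=q+3,\qquad D=\Lambda-k .
\]
Then
\begin{equation}\label{exponents}
k+\gamma-2=1+\Lambda\beta,\qquad k(1-\beta)+\gamma-2=1+D\beta .
\end{equation}

\begin{proposition}\label{output}
There are a finitely presented group $O\in\Cc$ with $\delta_O\preceq x^{2+\epsilon}$, and for each binary string $w$ of length $m\geq1$ a word $z_w$ of length $\asymp m^2$ in its generators, such that:
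\begin{enumerate}
\item $|z_w^j|_O\lesssim jm^\gamma+m^{\kappa_1}$ for all $w$ and $j\geq 0$, where $\kappa_1\geq2$ does not depend on $\Lambda$;
\item for each $m$, some $w$ of length $m$ satisfies $|z_w^j|_O\gtrsim jm^\gamma$ for all $j\geq 0$.
\end{enumerate}
The word $z_w$ is obtained by substituting $w$ and the $m^2$th power of a letter into a fixed word.
\end{proposition}

\begin{proof}
Let
\[
f(w)=\min_{|w'|=m}2^{\Lambda V(w,w')-q\lfloor\log_2m\rfloor},\qquad\text{so that}\qquad\max_{|w|=m}f(w)\asymp m^\gamma .
\]
Regard binary strings as positive words in a free group of rank two. Consider the program on pairs $(w,i)$, with $i$ in an infinite cyclic register, whose only move adds $1$ to $i$. Its guard is that $w$ is a nonempty binary string and $i\geq f(w)$. One verifies this by guessing $w'$, so the program has a degree independent of $\Lambda$. Apply Proposition \ref{compile}, with an exponent $D_1$ independent of $\Lambda$, to obtain $\N_1$. Let $O=S_{\N_1,1}$, generated by the edges of its chain, and let $z_w=Z_W$ for $W=W_{(w,m^2)}$. Corollary \ref{embedA} and Proposition \ref{translation} give $O\in\Cc$ and $\delta_O\preceq x^{2+\epsilon}$.

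Let $i_0=\min\{m^2,\lceil f(w)\rceil\}$. At most $m^2$ moves lead from $(w,m^2)$ to $(w,i_0)$. By \eqref{conj} and Proposition \ref{compile}(2), $z_w$ is conjugate to a word of length $\lesssim m^\gamma$ by a word of length $\lesssim m^{2D_1+2}$. This gives (1).

A computation starting at $W$ visits the base vertex. By the proof of Proposition \ref{compile}(1), it therefore follows a path in the graph of the program. So all of its sizes are at least $i_0$, and (2) follows from Proposition \ref{translation}.
\end{proof}

\subsection*{Exponents between $2$ and $3$}
Let $\xi_w$ be the prefix of $z_wz_wz_w\cdots$ of length $m^k-1$. List the points of $\{1,\dots,m\}^k$ by sweeping back and forth, so that consecutive points differ by $1$ in one coordinate.

We define a second program, with one register for $w$ and $k$ infinite cyclic counters. For each counter, each sign, and each generator or inverse generator $g$ of $O$, there is a move which changes that counter by that sign and has output $g$. Its guard requires that $w$ is a binary string of some length $m\geq1$, that the move leads from the $s$th point of the list to the $(s+1)$st for some $s$, and that $g$ is the $s$th letter of $\xi_w$. There is also an \emph{idle} move, which is always allowed, changes nothing, and has no output.

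Apart from idle loops and isolated vertices, the graph of this program consists of one segment for each $w$. The segment has output $\xi_w$, and its vertices have size $\asymp m$ and at least $m$. The position of a point in the list is found by $O(k)$ arithmetic operations, so the degree of the program is bounded independently of $\Lambda$.

Let $D_0$ be given by Proposition \ref{compile} for this degree and $d$. Since $k/\Lambda\to\beta$ and $D/\Lambda\to1-\beta$, we may now fix $\Lambda$ so that
\[
k\geq4,\qquad D\geq D_0,\qquad D\beta\geq\kappa_1,\qquad D\geq k\epsilon .
\]
Let $\N$ be the resulting machine. Give each marked edge the output of its move, and give the other edges no output.

\begin{theorem}\label{dehnA}
The group $S_{\N,O}\in\Cc$ has Dehn function $x^{2+\beta}$.
\end{theorem}

\begin{proof}
\emph{The upper bound.} The rooms have Dehn function $\preceq x^{2+\epsilon}$. By Proposition \ref{upper} and Lemma \ref{control}(1), it remains to show that a middle face in a copy of $E_0$ has area $\lesssim\ell n^{1+\beta}$.

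Let $N\leq n$ be the number of marked edges in $h$. Let $M\leq N$ be the largest length in $O$ of the output of a subpath of $h$. The contents of the face have length at most some integer $\mu\asymp\ell+M$. Cut $h$ into at most $1+N/\mu$ pieces, each with at most $\mu$ marked edges. At the start of a piece, take a geodesic word for the content and carry it along by corridors. With free reduction its length stays at most $3\mu$. At the end of the piece, replace it by a geodesic word at cost $\lesssim\mu^{2+\epsilon}$. Including the caps, the area is
\begin{equation}\label{facearea}
\lesssim\ n\mu+N\mu^{1+\epsilon}+\mu^{2+\epsilon}\ \lesssim\ \ell n^{1+\epsilon}+nM+NM^{1+\epsilon}.
\end{equation}
This is enough if $M$ is bounded.

By Lemma \ref{control}(2) and Proposition \ref{compile}(1), we may therefore assume that $N\geq3$, and that $h$ is the history of a computation with ends of size $\lesssim\ell$ which follows a path in the component of some string $w$. Let $m=|w|$. Then $m\lesssim\ell$, and $Nm^D\lesssim n$ by Proposition \ref{compile}(3). The output of any subpath of $h$ is freely equal to a subword of $\xi_w^{\pm1}$ of length at most $\min\{N,m^k\}\leq N^\beta m^{k(1-\beta)}$. By Proposition \ref{output}(1) and \eqref{exponents},
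\[
M\ \lesssim\ N^\beta m^{k(1-\beta)+\gamma-2}+m^{\kappa_1}\ \lesssim\ m\,(Nm^D)^\beta\ \lesssim\ \ell n^\beta .
\]
Also $M\leq m^k$, so $NM^\epsilon\leq Nm^D\lesssim n$. Hence \eqref{facearea} is $\lesssim\ell n^{1+\beta}$.

\emph{The lower bound.} For large $m$, let $n=m^\Lambda$ and choose $w$ as in Proposition \ref{output}(2). By \eqref{exponents}, $|\xi_w|_O\gtrsim m^{k-2+\gamma}=mn^\beta$. Traverse the segment of $w$, make $m^k$ idle moves, and return. Realize this path using Proposition \ref{compile}(2), and delete backtracks. No marked steps cancel. We obtain a reduced computation from a configuration $W$ of size $\asymp m$ to itself, whose history $h$ has length $\lesssim n$ and trivial output. By Proposition \ref{compile}(3), the idle stage occupies $\gtrsim n$ edges of $h$.

Let $j=\lceil n/m\rceil+1$. By \eqref{conj}, the two lifts of $Z_W^j$ starting at the ends of $h$, with their first letters removed, are the rails of a ladder. Its boundary has length $\lesssim n$. It has $j-1$ faces in copies of $E_0$, each with content $\xi_w^{-1}\zeta\xi_w$ throughout the idle stage. By Proposition \ref{lower}, its area is $\gtrsim(n/m)\cdot n\cdot mn^\beta=n^{2+\beta}$.
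\end{proof}

\subsection*{Raising the exponent}

\begin{lemma}\label{plusone}
Suppose $G\in\Cc$ is finitely presented and has Dehn function $x^\alpha$, with $\alpha\geq2$. Then some finitely presented $G'\in\Cc$ has Dehn function $x^{\alpha+1}$.
\end{lemma}

\begin{proof}
Take a finite presentation of $G$ with generating set $Y$. Add generators $\zeta$, $\zeta'$ and $s_y$ for $y\in Y$, with relations
\[
s_y^{-1}z\,s_y=y^{-1}z\,y\quad(z\in Y\cup\{\zeta\}),\qquad[s_y,\zeta']=1 .
\]
The result is $G'=B*_F(F\times\langle\zeta'\rangle)$, where $F$ is free on the $s_y$ and is a retract of $B\cong(G*\langle\zeta\rangle)\times F$. By Lemma \ref{cat0}, $G'\in\Cc$.

A null-homotopic word of length $n$ that involves $\zeta'$ contains a subword $\zeta'^{\pm1}u\,\zeta'^{\mp1}$, where $u$ is a word in the generators of $B$ representing an element of $F$. At cost $\lesssim n^\alpha$ we may delete all letters of $u$ other than the $s_y^{\pm1}$, and then cancel the two letters $\zeta'$. This shortens the word, so $\delta_{G'}\preceq x^{\alpha+1}$.

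Conversely, let $w$ be a null-homotopic word for $G$ of length at most $n$ and area $\gtrsim n^\alpha$. Let $s_w$ be its copy in the letters $s_y$. Then $s_w$ commutes with $\zeta$ and $\zeta'$. In any diagram for $[s_w,(\zeta\zeta')^n]$, there are $n$ disjoint $\zeta'$--corridors joining opposite sides. Retracting to $F$ shows that their sides are freely equal to $s_w$. The retraction $G'\to G*\langle\zeta\rangle$ given by $s_y\mapsto y$ and $\zeta'\mapsto1$ sends each relator to a relator of $G$ or to a freely trivial word. So the region between two consecutive corridors has at least the area of $[w,\zeta]$ in $G*\langle\zeta\rangle$, which is at least the area of $w$ in $G$. The total is $\gtrsim n^{\alpha+1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Clearly (1) implies (2), and (2) implies (3) by Lemma \ref{necessary}. Let $\alpha\geq2$ be minimax. Its fractional part $\beta$ is also minimax. There is a finitely presented group in $\Cc$ with Dehn function $x^{2+\beta}$: take $\Z^2$ if $\beta=0$, and use Theorem \ref{dehnA} otherwise. Applying Lemma \ref{plusone} a total of $\lfloor\alpha\rfloor-2$ times proves (1).
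\end{proof}

\end{document}
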